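\documentclass[11pt,a4paper]{amsart}

\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\jb}{\langle}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Pot}{\mathcal{V}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Hess}{\mathcal{A}}
\newcommand{\Green}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
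\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\title[Stability of waves with vorticity]{On the stability of solitary water waves with distributed vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solitary capillary-gravity waves traveling downstream on a current of finite depth, whose velocity profile is strictly concave but otherwise arbitrary. When the surface tension is strong, we prove that the waves of small amplitude are orbitally stable as solutions of the free boundary Euler equations. Perturbations are measured at the level of the energy and the enstrophy, they may change the distribution of vorticity, and no bound in a stronger norm is assumed. The result follows from a stability criterion for waves of any amplitude, which carries the energy-momentum method of Varholm, Wahl\'en, and Walsh over from a point vortex to a continuum of vorticity.

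As a second application, we show that an increasing concave current with a free surface is itself nonlinearly stable, for all positive values of gravity and surface tension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The current in a river or a tidal channel is retarded by the bed, so the waves on its surface move through water whose vorticity is spread over the entire depth. Steady waves in this situation have a long history. Burns \cite{Burns} determined the speed of long waves, Benjamin \cite{Benjamin} gave a formal description of the solitary wave, and Groves and Wahl\'en \cite{GW07} constructed solitary capillary-gravity waves for an arbitrary distribution of vorticity. Much less is understood about the dynamics. To our knowledge, no solitary wave on a current with non-constant vorticity has been shown to be nonlinearly stable. The purpose of this paper is to prove such a result.

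We work in two dimensions, and choose units in which the density and the undisturbed depth are $1$. At time $t$ the fluid fills a domain $\Omega_t$ between the bed $\{y=0\}$ and a free surface $S_t$, which need not be a graph. The velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\partial_t u+(u\cdot\nabla)u=-\nabla p-ge_2,\quad \nabla\cdot u=0 &&\text{in }\Omega_t,\\
&u_2=0 &&\text{on }\{y=0\},\\
&S_t\text{ has normal velocity }u\cdot n,\quad p=-\sigma\kappa &&\text{on }S_t,\\
&u\to U(y)e_1,\quad p\to g(1-y),\quad S_t\to\{y=1\} &&\text{as }\abs{x}\to\infty.
\end{aligned}
\right.
\end{equation}
Here $g>0$ is the gravitational acceleration, $\sigma>0$ is the coefficient of surface tension, $\kappa$ is the curvature (positive in a trough), and $U$ is the profile of the current. The vorticity is $\omega=\curl u=\partial_xu_2-\partial_yu_1$, and we write $\nabla^\perp=(-\partial_y,\partial_x)$.

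For $c>\max U$, set
\[
I_n(c)\coloneqq\int_0^1\frac{dy}{(c-U(y))^n}.
\]
The function $I_2$ decreases from $\infty$ to $0$, so there is a unique $c_0>\max U$ with $gI_2(c_0)=1$. This is the speed of long waves moving downstream. The critical surface tension is
\begin{equation}\label{sigma0}
\sigma_0\coloneqq\int_0^1(c_0-U)^2\theta_0^2\,dy,\qquad \theta_0(y)\coloneqq g\int_0^y\frac{ds}{(c_0-U(s))^2}.
\end{equation}
In still water, $\sigma>\sigma_0$ is the usual condition that the Bond number exceed $1/3$.

Our main result can be summarized as follows. The quantity $\dist$ is defined in \eqref{dist}. It measures the distance to the translates of the wave, with the surface in an energy norm, and with the velocity and the vorticity in $L^2$.

\begin{theorem}[Main result]\label{main}
Suppose that $U\in C^\infty([0,1])$ satisfies $U''<0$, and that $\sigma>\sigma_0$. For every $c<c_0$ sufficiently close to $c_0$, the system \eqref{euler} has a symmetric solitary wave of speed $c$, approximated by a KdV wave of depression. This wave is orbitally stable: there exist $\rho_0,C>0$ such that any solution on an interval $[0,t_0)$ with $\dist(\Omega_0,u(0))<\rho_0$ obeys
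\begin{equation}\label{stable}
\sup_{t\in[0,t_0)}\dist(\Omega_t,u(t))\le C\dist(\Omega_0,u(0)).
\end{equation}
\end{theorem}

Theorem~\ref{small theorem} contains the precise statement. Note that the vorticity is not assumed to be small, and that $U$ need not be monotone; parabolic and logarithmic profiles are included. The constants $\rho_0$ and $C$ depend on the wave, but not on $t_0$ or on any higher norm of the solution. In particular, the estimate persists if the surface steepens or overturns on small scales. It is an a priori estimate, valid for as long as the solution exists. We do not study the Cauchy problem, for which we refer to \cite{CoutandShkoller,ShatahZeng} in related geometries.

Our approach comes from the work of Varholm, Wahl\'en, and Walsh \cite{VWW} on waves with a point vortex. They showed that the method of Grillakis, Shatah, and Strauss \cite{GSS} survives when the Poisson map depends on the state and is not surjective, and when the conserved quantities are smooth only on a subspace of the energy space. Stability is still decided by the convexity of a scalar function $d(c)$. Following Mielke \cite{Mielke}, they study the second variation through an \emph{augmented potential}, obtained by minimizing out the velocity potential.

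With distributed vorticity, the Poisson structure again depends on the state \cite{LMMR}, but the theorem of \cite{VWW} does not apply as stated. The energy and momentum must be corrected by Casimir functionals, which in general are not twice Fr\'echet differentiable on $L^2$. Moreover, the velocity is a field on a moving domain, and can no longer be encoded by a trace. We overcome this in three steps.

First, we minimize out the velocity and the vorticity together, by convex duality. The concavity of $U$ enters here, as Arnold's condition \cite{Arnold} on the relation between vorticity and stream function. The outcome is an exact splitting of the augmented Hamiltonian into a functional of the domain and a nonnegative remainder. Second, we describe the domain by the square root of the derivative of a conformal map, as in Carleman's proof of the isoperimetric inequality \cite{Carleman}. The surface energy is then quadratic, and the augmented potential is smooth on the energy space itself. This is why we need no bound in a stronger norm. Third, we use the convexity of $d$ through its tangent line, in the manner of Shatah \cite{Shatah}, so that the Casimirs never have to be differentiated.

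The earlier results closest to ours are the following. For \emph{constant} vorticity, Groves and Wahl\'en \cite{GW15} proved that a set of small solitary waves is stable as a whole, under perturbations having the same constant vorticity, and conditionally on a bound in a stronger norm. Their work extends the irrotational theory of Buffoni \cite{Buffoni}. For general vorticity, Constantin and Strauss \cite{CS07} obtained formal and linear stability properties of periodic gravity waves, using the variational principles of \cite{CSS}. Those principles are also the origin of our functional \eqref{lagrangian}. Buffoni and Burton \cite{BB}, building on \cite{BT}, proved conditional stability for a set of periodic minimizers with vorticity, when the surface is an elastic sheet that resists bending. More recently, the theory of \cite{VWW} has been applied to other waves carrying point vortices \cite{SWZ}, conditional stability has been proved for three-dimensional irrotational waves \cite{GLLWY}, and waves with compactly supported vorticity have been studied in the series containing \cite{DZ}. Conformal variables were used to construct steady waves with general vorticity in \cite{WW}. For the linear stability and instability of the current itself, see \cite{Yih,HurLin,LiuZeng}.

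We leave open the case of weak surface tension, and that of waves moving upstream on a concave current. Our criterion allows any amplitude, but we verify its hypotheses only for small waves.

\subsection*{Plan of the article}
Section~\ref{setting section} contains the formulation and the statements, including the general criterion, Theorem~\ref{general theorem}. In Section~\ref{structure section} we construct the conserved quantities and prove the splitting. The criterion is proved in Section~\ref{general section}. It is applied to small solitary waves in Section~\ref{small section}, and the current itself is treated in Section~\ref{shear section}. Two appendices supply the mapping properties of the conformal variables and the first variation of the Lagrangian.

\section{General setting and main results}\label{setting section}

\subsection{Formulation and hypotheses}

The following is in force throughout.

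\begin{assumption}[Current]\label{current assumption}
The profile $U\in C^\infty([0,1])$ satisfies $U''<0$ on $[0,1]$.
\end{assumption}

Fix a number $c_->\max U$, smaller than all the wave speeds under consideration. Let $\gamma\coloneqq-U'$ be the vorticity of the current. We extend $U$ and $\gamma$ \emph{separately} to smooth functions on $\R$, in such a way that $\sup U<c_-$, that $\gamma'>0$, and that $U$ and $\gamma'$ are constant near $+\infty$ and near $-\infty$. For $c>c_-$, put
\[
V_c\coloneqq c-U,\qquad \Psi_c(s)\coloneqq\int_0^sV_c,\qquad m_c\coloneqq\Psi_c(1),
\]
and define $G_c\colon\R\to\R$ by
\[
G_c'(\Psi_c(s))=\gamma(s),\qquad G_c(0)=\tfrac12V_c(0)^2 .
\]
Then $G_c''\circ\Psi_c=\gamma'/V_c$ lies between two positive constants, locally uniformly in $c$. Moreover,
\begin{equation}\label{G identity}
\Psi_c''=V_c'=\gamma\quad\text{and}\quad G_c\circ\Psi_c=\tfrac12V_c^2\qquad\text{on }[0,1].
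\end{equation}
The Legendre transform of $G_c$ is denoted by $G_c^*$.

Next we describe the fluid domain. Let $\Sigma\coloneqq\{\zeta=\alpha+i\beta:0<\beta<1\}$, and set
\[
\X\coloneqq L^2(\R;\R),\qquad \Y\coloneqq H_0^1(\Sigma)\cap L^\infty(\Sigma).
\]
Unlabeled norms and inner products are those of $\X$, and $H^\infty$ is the intersection of all the Sobolev spaces $H^j$. To each $a\in\X$ we associate
\[
b(\zeta)\coloneqq\frac1{\sqrt{2\pi}}\int_\R\frac{e^{ik\zeta}}{\cosh k}\,\hat a(k)\,dk .
\]
This function is holomorphic for $\abs\beta<1$, is real for $\beta=0$, and satisfies $\re b=a$ for $\beta=1$. Let $z=x+iy$ be a holomorphic function, real for $\beta=0$, such that
\[
z'=(1+b)^2 .
\]
We will use the abbreviations
\[
f\coloneqq z'-1=2b+b^2,\qquad J\coloneqq\abs{z'}^2,\qquad \eta(\alpha)\coloneqq\int_0^1\re f\,d\beta .
\]
Thus $1+\eta$ is the height of the curve $z(\cdot+i)$. In integrals over $\R$, the functions $b$ and $f$ are evaluated at $\beta=1$. Along this curve we have
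\begin{equation}\label{length}
ds-dx=(\abs{z'}-\re z')\,d\alpha=2(\im b)^2\,d\alpha .
\end{equation}

We call $a$ \emph{admissible} if $a\in H^2(\R)$, and $z$ is injective with $z'\ne0$ on $\overline\Sigma$. A \emph{state} is a pair $(\Omega,u)$, where $\Omega=z(\Sigma)$ for an admissible $a$, and where $u\in C^1(\overline\Omega;\R^2)$ is such that $u-U(y)e_1$ and $\omega-\gamma(y)$ belong to $L^2(\Omega)$ and vanish at infinity. The domain determines its parameterization $z$ up to a shift of $\alpha$. Functions on $\Sigma$ and on $\Omega$ will be identified through $z$.

By a \emph{solution} on $[0,t_0)$ we mean a classical solution of \eqref{euler}, with $u$ of class $C^2$, such that:
\begin{enumerate}[label=\rm(\roman*)]
\item each $(\Omega_t,u(t))$ is a state, and the parameterizations can be chosen so that $t\mapsto a(t)\in\X$ is continuous;
\item the limits in \eqref{euler}, as well as the decay of $\omega-\gamma(y)$ and of the slope of $S_t$, are uniform on compact time intervals.
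\end{enumerate}

\begin{remark}
The conditions on the domain in (i) hold if $S_t$ is a graph that stays away from the bed, and whose elevation is continuous in time with values in $H^3(\R)$. Indeed, $\beta$ is the harmonic function on $\Omega_t$ equal to $0$ on the bed and to $1$ on $S_t$, so this is a matter of standard elliptic regularity.
\end{remark}

For $\chi\in\Y$, the function
\begin{equation}\label{psi}
\psi\coloneqq\Psi_c(\beta)+\chi
\end{equation}
serves as a trial stream function in the frame moving with speed $c$. Writing $Q_c(\beta,\chi)\coloneqq G_c(\psi)-G_c(\Psi_c(\beta))-\gamma(\beta)\chi$, we define the \emph{Lagrangian}
\begin{multline}\label{lagrangian}
\Lag_c(a,\chi)\coloneqq\int_\R\Big(2\sigma(\im b)^2+\frac g2\eta^2(1+\re f)\Big)\,d\alpha\\
-\int_\Sigma\Big(\frac12V_c^2\abs f^2+\frac12\abs{\nabla\chi}^2+\gamma\chi(J-1)+Q_cJ\Big)\,d\alpha\,d\beta ,
\end{multline}
where $V_c$ and $\gamma$ are evaluated at $\beta$. It is invariant under translation and reflection in $\alpha$. The next lemma is proved in Appendix~\ref{spaces appendix}.

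\begin{lemma}[Augmented potential]\label{potential lemma}
The Lagrangian is a smooth function of $(a,\chi,c)\in\X\times\Y\times(c_-,\infty)$, and it is strictly concave in $\chi$. One has $D_\chi\Lag_c(a,\chi)=0$ if and only if
\begin{equation}\label{elliptic}
\Delta\psi=JG_c'(\psi)\qquad\text{in }\Sigma .
\end{equation}
If $(a_*,\chi_*,c_*)$ solves \eqref{elliptic} and $a_*\in H^1(\R)$, then for $(a,c)$ near $(a_*,c_*)$ in $\X\times\R$ there is a unique solution $\chi_c(a)\in\Y$, and it depends smoothly on $(a,c)$.
\end{lemma}

On such a neighborhood, the \emph{augmented potential} is the smooth functional
\[
\Pot_c(a)\coloneqq\Lag_c(a,\chi_c(a)).
\]
By uniqueness, it inherits the symmetries of $\Lag_c$. We identify its derivatives with elements of $\X$ and operators on $\X$ in the usual way.

\begin{assumption}[Bound state]\label{bound state assumption}
The pair $(a_*,\chi_*)$ is a critical point of $\Lag_{c_*}$, where $c_*>c_-$, and $a_*\in H^\infty(\R)$ is admissible, even, and nonzero.
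\end{assumption}

We will see in Lemma~\ref{wave lemma} that bound states are exactly the smooth symmetric solitary waves whose vorticity and relative stream function satisfy $\omega=G_{c_*}'(\psi)$. They may be large, and they may overhang.

\begin{assumption}[Spectrum]\label{spectrum assumption}
The self-adjoint operator $\Hess\coloneqq D^2\Pot_{c_*}(a_*)$ has one simple negative eigenvalue, its kernel is spanned by $a_*'$, and the rest of its spectrum is positive and bounded away from $0$.
\end{assumption}

Since $a_*'$ is odd, $\Hess$ is then invertible on even functions. The implicit function theorem provides a smooth curve $c\mapsto a_c$ of even critical points of $\Pot_c$, with $a_{c_*}=a_*$. The \emph{moment of instability} is
\[
d(c)\coloneqq\Pot_c(a_c).
\]

\subsection{Main results on stability}

Consider a state together with a parameterization $z$. With $\psi$ as in \eqref{psi}, viewed as a function on $\Omega$, define the residual
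\[
\Res(c,\chi)\coloneqq\norm{u-ce_1-\nabla^\perp\psi}_{L^2(\Omega)}+\norm{\omega-G_c'(\psi)}_{L^2(\Omega)} .
\]
The distance from the state to the orbit of the wave is
\begin{equation}\label{dist}
\dist(\Omega,u)\coloneqq\inf_z\big(\norm{a-a_*}+\Res(c_*,\chi_*)\big),
\end{equation}
where the infimum is over all parameterizations of $\Omega$. In other words, we carry the stream function and vorticity of the wave over to $\Omega$ by a conformal map, and make the comparison there. By Lemma~\ref{spaces lemma}, the term $\norm{a-a_*}$ controls the difference of the surface elevations in $L^2\cap L^\infty$, and the difference of the tangent vectors in $L^1+L^2$.

We say that the wave is \emph{orbitally stable} if there exist $\rho_0,C>0$ such that \eqref{stable} holds for every solution with $\dist(\Omega_0,u(0))<\rho_0$.

\begin{theorem}[Stability criterion]\label{general theorem}
Under Assumptions~\ref{current assumption}--\ref{spectrum assumption}, the wave is orbitally stable if $d''(c_*)>0$.
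\end{theorem}

In the next statement we take $c_-<c_0$, and $I_n$ stands for $I_n(c_0)$.

\begin{theorem}[Small-amplitude waves]\label{small theorem}
Let $\sigma>\sigma_0$. For every sufficiently small $\eps>0$, there is a bound state with speed $c_*=c_0-\eps^2$ for which Assumptions~\ref{bound state assumption} and \ref{spectrum assumption} hold and $d''(c_*)>0$. This wave is therefore orbitally stable. Its surface is a graph, and its elevation $\eta_\eps$ satisfies
\begin{equation}\label{asymptotics}
\eps^{-2}\eta_\eps(X/\eps)\longrightarrow-\frac{2I_3}{gI_4}\sech^2\bigg(g\sqrt{\frac{I_3}{2(\sigma-\sigma_0)}}\,X\bigg)\qquad\text{in }L^2(\R)\text{ as }\eps\to0 .
\end{equation}
\end{theorem}

The current itself corresponds to $(a_*,\chi_*)=(0,0)$, for any choice of $c_*$.

\begin{theorem}[Shear flows]\label{shear theorem}
Suppose that $U'(1)\ge0$, and let $g,\sigma>0$ be arbitrary. Then the current is stable. That is, for every $c_*>\max U$ close enough to $\max U$, the estimate \eqref{stable} holds with $(a_*,\chi_*)=(0,0)$ whenever the initial distance is sufficiently small.
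\end{theorem}

\section{Energy--Casimir structure for water waves with vorticity}\label{structure section}

\subsection{The augmented Hamiltonian}

Since the current does not decay, the conserved quantities have to be renormalized. Given a state and a large number $N$, let $\Omega^N$ and $S^N$ be the parts of the domain and the surface where $\abs x<N$, with $S^N$ oriented from left to right. Set
\begin{multline*}
E_c^N\coloneqq\int_{\Omega^N}\Big(\frac12\abs{u-ce_1}^2+G_c^*(\omega)\Big)\,dx\,dy
+\int_{S^N}\Big(\frac g2(y-1)^2\,dx+\sigma(ds-dx)\Big)\\
+m_c\int_{S^N}(u-ce_1)\cdot d\ell+2N\int_0^1V_c^2 .
\end{multline*}
This is a combination of the energy, the horizontal momentum, the mass, a Casimir, and the circulation along the surface. The following identity is the basis for everything else.

\begin{lemma}[Splitting]\label{splitting lemma}
For every state and every $c>c_-$, the limit $E_c\coloneqq\lim_{N\to\infty}E_c^N$ exists. For every $\chi\in\Y$,
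\begin{equation}\label{splitting}
E_c=\Lag_c(a,\chi)+\int_\Omega\Big(\frac12\abs{u-ce_1-\nabla^\perp\psi}^2+G_c^*(\omega)+G_c(\psi)-\omega\psi\Big)\,dx\,dy .
\end{equation}
In particular, with a constant $C$ that is independent of the state and of $\chi$, and locally uniform in $c$,
\begin{equation}\label{two sided}
C^{-1}\Res(c,\chi)^2\le E_c-\Lag_c(a,\chi)\le C\Res(c,\chi)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We drop the subscript $c$ and write $v\coloneqq u-ce_1$. As $G''$ is bounded above and below, $G^*(\omega)+G(\psi)-\omega\psi$ is comparable to $\abs{\omega-G'(\psi)}^2$. Hence \eqref{two sided} follows from \eqref{splitting}. For a fixed state we have $f\in L^2\cap L^\infty$ and $y-\beta\in L^2(\Sigma)$. It follows that both terms on the right-hand side of \eqref{splitting} are finite, and continuous in $\chi$ for the $H_0^1$ norm. We may therefore assume that $\chi\in C_c^\infty(\Sigma)$.

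Because $\curl(\psi v)=\omega\psi+v\cdot\nabla^\perp\psi$, we have the pointwise identity
\begin{multline*}
\tfrac12\abs v^2+G^*(\omega)=\tfrac12\abs{v-\nabla^\perp\psi}^2+\big(G^*(\omega)+G(\psi)-\omega\psi\big)\\
-\big(\tfrac12\abs{\nabla\psi}^2+G(\psi)\big)+\curl(\psi v).
\end{multline*}
Now $\psi=0$ on the bed, $\psi=m$ on the surface, and $v_2\to0$ at infinity. By Stokes' theorem, the integral of $\curl(\psi v)$ over $\Omega^N$ is $-m\int_{S^N}v\cdot d\ell+o(1)$, which cancels the circulation in $E_c^N$. By \eqref{length}, the remaining surface integral tends to the first integral in \eqref{lagrangian}. It thus suffices to show that
\[
Z^N\coloneqq\int_{\Omega^N}\big(\tfrac12\abs{\nabla\psi}^2+G(\psi)\big)\,dx\,dy-2N\int_0^1V^2
\]
converges to the integral over $\Sigma$ in \eqref{lagrangian}.

Choose real $\alpha_\pm$ with $z(\alpha_\pm)=\pm N$. Since $\partial_\beta x=-\im f$ tends to zero at infinity, $x(\alpha_\pm+i\beta)=\pm N+o(1)$ uniformly in $\beta$. Changing variables, we get
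\[
Z^N=\int_{\alpha_-}^{\alpha_+}\!\int_0^1\big(\tfrac12\abs{\nabla\psi}^2+G(\psi)J-V^2\re z'\big)\,d\beta\,d\alpha+o(1).
\]
By \eqref{G identity}, $G(\psi)=\frac12V^2+\gamma\chi+Q$. The last integrand is therefore
\[
\tfrac12V^2\abs f^2+\tfrac12\abs{\nabla\chi}^2+\gamma\chi(J-1)+QJ+\partial_\beta(V\chi),
\]
and the final term integrates to zero.
\end{proof}

\begin{lemma}[Conservation]\label{conservation lemma}
There are functionals $E$ and $P$, independent of $c$, such that $E_c=E-cP$. Both are constant along solutions.
\end{lemma}

\begin{proof}
From the definition of $G_c$,
\[
G_c^*(\gamma(s))=\gamma(s)\Psi_c(s)-\tfrac12(c-U(0))^2-\int_0^s\gamma V_c ,
\]
so $G_c^*+c^2/2$ is affine in $c$. The same is true of $m_c$, and of $\int_0^1V_c^2-cm_c=-\int_0^1UV_c$. Hence $E_c^N$ is affine in $c$, and so is its limit.

Fix a compact time interval. For large $N$, the surface is a graph $y=h(t,x)$ over $\abs x\ge N$. Let $[\,\cdot\,]$ denote the value at $x=N$ minus the value at $x=-N$, and put $\jb{h_x}\coloneqq(1+h_x^2)^{1/2}$. For any smooth $\Phi$, the equations \eqref{euler} give
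\begin{align*}
\frac d{dt}\int_{\Omega^N}\Phi(\omega)&=-\Big[\int_0^h\Phi(\omega)u_1\,dy\Big],\\
\frac d{dt}\int_{\Omega^N}u_1&=-\Big[\int_0^h(u_1^2+p)\,dy-\frac{\sigma}{\jb{h_x}}\Big],\\
\frac d{dt}\Big(\int_{\Omega^N}e+\sigma\abs{S^N}\Big)&=-\Big[\int_0^h(e+p)u_1\,dy-\frac{\sigma h_xh_t}{\jb{h_x}}\Big],\\
\frac d{dt}\int_{S^N}u\cdot d\ell&=-\Big[\big(p+gy-\tfrac12\abs u^2+u_1(u_1+h_xu_2)\big)\big|_{y=h}\Big],
\end{align*}
where $e\coloneqq\frac12\abs u^2+g(y-1)$ and $h_t=u_2-h_xu_1$. Up to a constant depending on $N$ and $c$, the quantity $E_c^N$ is a linear combination of the four that are differentiated here. Each flux has the same limit at $+\infty$ as at $-\infty$, uniformly in time. Thus $E_c^N(t)-E_c^N(0)\to0$ as $N\to\infty$, for every $c$.
\end{proof}

\subsection{Traveling waves}

\begin{lemma}\label{wave lemma}
Let $a\in H^\infty(\R)$ be admissible, and let $\chi\in\Y$ solve \eqref{elliptic}. Then $(a,\chi)$ is a critical point of $\Lag_c$ if and only if, in the physical variables,
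\begin{equation}\label{bernoulli}
\tfrac12\abs{\nabla\psi}^2-G_c(m_c)+g(y-1)-\sigma\kappa=0\qquad\text{on the surface.}
\end{equation}
In that case, $u=ce_1+\nabla^\perp\psi$ and $p=G_c(\psi)-\frac12\abs{\nabla\psi}^2-g(y-1)$, translated with speed $c$ along with $\Omega$, form a solution of \eqref{euler}.
\end{lemma}

\begin{proof}
Elliptic regularity shows that $\chi\in H^\infty(\Sigma)$. The first assertion is proved in Appendix~\ref{variation appendix}. On $\Omega$, equation \eqref{elliptic} reads $\Delta\psi=G_c'(\psi)$, and so $v=\nabla^\perp\psi$ satisfies $(v\cdot\nabla)v=\nabla(\frac12\abs{\nabla\psi}^2-G_c(\psi))$. This is the steady Euler equation. The kinematic conditions hold since $\psi$ is constant on the bed and on the surface, and \eqref{bernoulli} says that $p=-\sigma\kappa$. The behavior at infinity follows from \eqref{G identity} and the decay of $f$ and $\chi$.
\end{proof}

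\section{Stability in the general setting}\label{general section}

Here we prove Theorem~\ref{general theorem}. Throughout the section, Assumptions~\ref{current assumption}--\ref{spectrum assumption} hold and $d''(c_*)>0$. Constants may depend on the wave, but never on the state. We write $P_*$ for the value of $P$ at the wave, and $e_-$ for a unit eigenvector belonging to the negative eigenvalue of $\Hess$.

The first lemma lets us vary the speed and the trial function in the residual.

\begin{lemma}\label{residual lemma}
If $(a,c)$ is sufficiently close to $(a_*,c_*)$, then for any state with parameter $a$,
\[
\abs{\Res(c,\chi_c(a))-\Res(c_*,\chi_*)}\le C\big(\norm{a-a_*}+\abs{c-c_*}\big).
\]
\end{lemma}

\begin{proof}
Put $\chi\coloneqq\chi_c(a)$. By Lemma~\ref{potential lemma}, it is enough to bound the left-hand side by a multiple of $\norm{\chi-\chi_*}_\Y+\abs{c-c_*}$. We have $ce_1+\nabla^\perp\psi=\nabla^\perp(\psi-cy)$, and
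\[
\psi-cy=c(\beta-y)-\int_0^\beta U+\chi .
\]
The Dirichlet integral is conformally invariant, and $\abs{\nabla(\beta-y)}=\abs f$ on $\Sigma$. The first term of $\Res$ therefore changes by at most $\abs{c-c_*}\norm f_{L^2(\Sigma)}+\norm{\nabla(\chi-\chi_*)}_{L^2(\Sigma)}$.

For the second term, note that $G_c'(\Psi_c(\beta))=\gamma(\beta)$ does not depend on $c$. Hence $w\coloneqq G_c'(\Psi_c+\chi)-G_{c_*}'(\Psi_{c_*}+\chi_*)$ satisfies $\abs w\le C(\abs{\chi-\chi_*}+\abs{c-c_*}\abs{\chi_*})$. We conclude by using
\[
\norm w_{L^2(\Omega)}\le\norm w_{L^2(\Sigma)}+\norm w_{L^\infty}\norm f_{L^2(\Sigma)}
\]
together with Lemma~\ref{spaces lemma}.
\end{proof}

\begin{lemma}\label{slope lemma}
We have $d'(c_*)=-P_*$. Moreover, $\dot a\coloneqq\partial_ca_c|_{c=c_*}$ satisfies $\jb{\dot a,e_-}\ne0$.
\end{lemma}

\begin{proof}
Apply \eqref{two sided} to the wave itself, with $\chi=\chi_c(a_*)$. It shows that $c\mapsto\Pot_c(a_*)$ lies below the affine function $c\mapsto E_c$, and touches it at $c=c_*$. Consequently,
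\[
\partial_c\Pot_{c_*}(a_*)=-P_*\qquad\text{and}\qquad\partial_c^2\Pot_{c_*}(a_*)\le0 .
\]
Since $D\Pot_c(a_c)=0$, we have $d'(c)=(\partial_c\Pot_c)(a_c)$, which gives the first claim. We also have $\Hess\dot a=-\partial_cD\Pot_{c_*}(a_*)$, and so
\[
d''(c_*)=\partial_c^2\Pot_{c_*}(a_*)-\jb{\Hess\dot a,\dot a}.
\]
Thus $\jb{\Hess\dot a,\dot a}\le-d''(c_*)<0$. This is impossible if $\dot a$ is orthogonal to $e_-$.
\end{proof}

We can now compare the distance with the conserved quantity
\[
W\coloneqq\abs{E_{c_*}-d(c_*)}+(P-P_*)^2 .
\]
For the lower bound only the \emph{domain} needs to be close to that of the wave, as measured by
\[
r(\Omega)\coloneqq\inf_{s\in\R}\norm{a(\cdot+s)-a_*}\le\dist(\Omega,u).
\]

\begin{lemma}\label{coercive lemma}
There exist $r_0,C>0$ such that the following hold for every state.
\begin{enumerate}[label=\rm(\alph*)]
\item If $r(\Omega)\le r_0$, then $\dist(\Omega,u)^2\le CW$.
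\item If $\dist(\Omega,u)<r_0$, then $W\le C\dist(\Omega,u)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $r_0<\norm{a_*}$, the infimum defining $r(\Omega)$ is attained. Choose the parameterization so that this happens at $s=0$. Then $\jb{a,a_*'}=0$. By Lemma~\ref{slope lemma}, when $r_0$ is small there is a speed $c$ with
\[
\jb{a-a_c,e_-}=0,\qquad\abs{c-c_*}\le Cr_0 .
\]
Because $a_c$ is even, $a-a_c$ is also orthogonal to $a_*'$. It therefore lies in the positive subspace of $\Hess$. Now $a_c$ is a critical point of $\Pot_c$, and $D^2\Pot_c$ is close to $\Hess$ on the segment from $a_c$ to $a$. After shrinking $r_0$, Taylor's theorem and \eqref{two sided} give a constant $\lambda>0$ such that
\[
E_c-d(c)\ge\lambda\big(\norm{a-a_c}^2+\Res(c,\chi_c(a))^2\big).
\]
On the other hand, $E_{c_*}=E_c+(c-c_*)P$ and $d'(c_*)=-P_*$, whence
\[
E_{c_*}-d(c_*)=\big(E_c-d(c)\big)+\big(d(c)-d(c_*)-(c-c_*)d'(c_*)\big)+(c-c_*)(P-P_*).
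\]
The second term is at least $\frac14d''(c_*)(c-c_*)^2$. Applying Young's inequality to the third, we arrive at
\[
\norm{a-a_c}^2+(c-c_*)^2+\Res(c,\chi_c(a))^2\le CW .
\]
Since $\norm{a_c-a_*}\le C\abs{c-c_*}$, the claim follows from Lemma~\ref{residual lemma}.

(b) Let $\dist(\Omega,u)<\delta<r_0$, and choose a parameterization for which $\norm{a-a_*}+\Res(c_*,\chi_*)<\delta$. If $\abs{c-c_*}\le\delta$, then $\Pot_c(a)=d(c)+O(\delta^2)$, while $\Res(c,\chi_c(a))=O(\delta)$ by Lemma~\ref{residual lemma}. From \eqref{two sided} we obtain
\[
E-cP=d(c)+O(\delta^2)=d(c_*)-(c-c_*)P_*+O(\delta^2).
\]
Taking $c=c_*$ and $c=c_*+\delta$ shows that $E_{c_*}-d(c_*)=O(\delta^2)$ and $P-P_*=O(\delta)$. Now let $\delta$ decrease to $\dist(\Omega,u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general theorem}]
Consider a solution with $\dist(\Omega_0,u(0))<\rho_0<r_0$. By Lemma~\ref{conservation lemma}, $W$ is constant in time. Lemma~\ref{coercive lemma} thus shows that
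\[
r(\Omega_t)\le\dist(\Omega_t,u(t))\le C\dist(\Omega_0,u(0))
\]
at each time when $r(\Omega_t)\le r_0$. The function $t\mapsto r(\Omega_t)$ is continuous. If $C\rho_0<r_0$, it can never reach the value $r_0$, and so the estimate holds on all of $[0,t_0)$.
\end{proof}

\section{Stability of small-amplitude solitary waves}\label{small section}

For every $c$, the pair $(0,0)$ is a critical point of $\Lag_c$, with value $0$. Lemma~\ref{potential lemma} therefore defines $\Pot_c$ near $a=0$, and we may write
\begin{equation}\label{taylor}
\Pot_c(a)=\tfrac12\jb{D^2\Pot_c(0)a,a}+T_c(a,a,a)+R_c(a).
\end{equation}
Here $T_c$ is a bounded symmetric trilinear form on $\X$, the remainder $R_c$ vanishes to fourth order at $0$, and all three terms are smooth in $c$. We first compute the quadratic and cubic terms, and then pass to the long-wave limit by a rescaling argument of the type introduced in \cite{FP}. The limiting equation is the KdV equation on a shear flow \cite{FJ}, with a capillary correction.

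\subsection{Expansion of the augmented potential}

Write $\eta=\eta_1+\eta_2$, where
\[
\eta_1\coloneqq2\int_0^1\re b\,d\beta,\qquad\eta_2\coloneqq\int_0^1\re b^2\,d\beta .
\]
Then $\hat\eta_1=2k^{-1}\tanh(k)\,\hat a$. We also put $q_c\coloneqq G_c''\circ\Psi_c=V_c''/V_c$ on $[0,1]$.

\begin{lemma}\label{quadratic lemma}
The operator $D^2\Pot_c(0)$ is the Fourier multiplier with symbol
\[
M_c(k)=4\,\frac{\tanh^2k}{k^2}\big(g+\sigma k^2-N_c(k)\big),
\]
where
\begin{equation}\label{N}
N_c(k)\coloneqq\min\Big\{\int_0^1V_c^2\big(\theta'^2+k^2\theta^2\big)\,d\beta:\ \theta(0)=0,\ \theta(1)=1\Big\}.
\end{equation}
Each $c$-derivative of $M_c$ is bounded uniformly in $k$, locally uniformly in $c$. Moreover,
\begin{equation}\label{symbol}
\begin{gathered}
M_{c_0}(k)\ge4(\sigma-\sigma_0)\tanh^2k,\qquad M_{c_0}(k)=4(\sigma-\sigma_0)k^2+O(k^4),\\
\partial_cM_{c_0}(0)=-8g^2I_3 .
\end{gathered}
\end{equation}
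\end{lemma}

\begin{proof}
Let $\xi\coloneqq2\int_0^\beta\re b$. This function is harmonic, $\nabla\xi=(2\im b,2\re b)$, and $\xi=\eta_1$ for $\beta=1$. Dropping the subscript $c$, the quadratic part of the Lagrangian is
\[
\frac12\int_\R(\sigma\eta_1'^2+g\eta_1^2)\,d\alpha-\int_\Sigma\Big(\frac12V^2\abs{\nabla\xi}^2+\frac12\abs{\nabla\chi}^2+2V'\chi\xi_\beta+\frac12q\chi^2\Big).
\]
Write $\chi=V\varphi$. Integration by parts gives
\[
\int_\Sigma\big(\abs{\nabla\chi}^2+q\chi^2\big)=\int_\Sigma V^2\abs{\nabla\varphi}^2,\qquad\int_\Sigma2V'\chi\xi_\beta=-\int_\Sigma V^2\nabla\varphi\cdot\nabla\xi .
\]
The integral over $\Sigma$ thus equals $\frac12\int_\Sigma V^2\abs{\nabla(\xi-\varphi)}^2$, where $\xi-\varphi$ has the boundary values $0$ and $\eta_1$. Maximizing the quadratic part over $\chi$, one frequency at a time, yields the formula for $M_c$. The bounds on its $c$-derivatives hold because $c\mapsto D^2\Pot_c(0)$ is smooth in the operator norm.

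The minimizer in \eqref{N} solves a regular linear boundary value problem, so $N_c(k)$ is smooth in $(c,k^2)$. We have $N_c(0)=1/I_2(c)$, and for $(c,k)=(c_0,0)$ the minimizer is the function $\theta_0$ in \eqref{sigma0}. Hence $N_{c_0}(k)=g+\sigma_0k^2+O(k^4)$. Using $\theta_0$ as a trial function shows that $N_{c_0}(k)\le g+\sigma_0k^2$ for all $k$. Finally, $I_2'=-2I_3$, so that $\partial_cN_{c_0}(0)=2g^2I_3$.
\end{proof}

For the rest of this section we assume that $\sigma>\sigma_0$, and that $c$ is close to $c_0$.

\begin{lemma}\label{cubic lemma}
For Schwartz functions $a_1,a_2,a_3$,
\[
T_c(a_1,a_2,a_3)=\frac1{\sqrt{2\pi}}\iint t_c(k_1,k_2)\,\hat a_1(k_1)\hat a_2(k_2)\hat a_3(-k_1-k_2)\,dk_1\,dk_2 .
\]
The symbol $t_c$ is continuous in $(c,k_1,k_2)$, it is bounded along with each of its $c$-derivatives, and $t_{c_0}(0,0)=4g^3I_4$.
\end{lemma}

\begin{proof}
The linearization $\chi^1\coloneqq D\chi_c(0)a$ solves $(-\Delta+q_c)\chi^1=-4\gamma\re b$ with Dirichlet conditions. Since $\chi^1$ maximizes the quadratic part of $\Lag_c$, the cubic part of $\Pot_c$ is the cubic part of $\Lag_c$ evaluated at $(a,\chi^1)$. Explicitly,
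\begin{multline*}
T_c(a,a,a)=g\int_\R(a\eta_1^2+\eta_1\eta_2)\,d\alpha-\int_\Sigma\Big(2V_c^2\abs b^2\re b+\gamma\chi^1\big(2\re b^2+4\abs b^2\big)\\
+2q_c(\chi^1)^2\re b+\tfrac16G_c'''(\Psi_c)(\chi^1)^3\Big).
\end{multline*}
Every term is an integral over $\Sigma$ of a product of three of the functions $a$, $\eta_1$, $\re b$, $\im b$, and $\chi^1$, with a coefficient that is smooth in $(c,\beta)$. For fixed $\beta$, each of these functions is obtained from $a$ by a Fourier multiplier. The symbols are continuous, and they are bounded uniformly in $(k,\beta)$ together with their $c$-derivatives. For $\chi^1$ this follows from the maximum principle for $-\partial_\beta^2+k^2+q_c$. This proves the representation and the bounds.

To find $t_c(0,0)$, we must evaluate the same expression at a constant $a$, omitting the integration in $\alpha$. The result is the coefficient of $a^3$ in $\max_\chi\ell(a,\chi)$, where $\ell$ is \eqref{lagrangian} without the $\alpha$-integration, and $\chi\in H_0^1(0,1)$. For constant $a$ we have $z'=h\coloneqq(1+a)^2$ and $y=h\beta$. The algebraic identity at the end of the proof of Lemma~\ref{splitting lemma} shows that $\max_\chi\ell=h\,v(h)$, with
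\[
v(h)\coloneqq\frac g2(h-1)^2+\int_0^1V_c^2-\min_{\psi(0)=0,\ \psi(h)=m_c}\int_0^h\Big(\frac12\psi_y^2+G_c(\psi)\Big)\,dy .
\]
For the minimizer, $\lambda\coloneqq\frac12\psi_y^2-G_c(\psi)$ is independent of $y$. One has $v(1)=0$ and $v'(h)=g(h-1)+\lambda$. When $h$ is near $1$ the minimizer is increasing, and the substitution $\psi=\Psi_c(s)$ gives
\[
h=\int_0^1\Big(1+\frac{2\lambda}{V_c(s)^2}\Big)^{-1/2}ds=1-I_2(c)\lambda+\frac32I_4(c)\lambda^2+O(\lambda^3).
\]
At $c=c_0$, this means that $\lambda=-g(h-1)+\frac32g^3I_4(h-1)^2+O(\abs{h-1}^3)$. Therefore $v(h)=\frac12g^3I_4(h-1)^3+O(\abs{h-1}^4)$, and $h\,v(h)=4g^3I_4a^3+O(a^4)$.
\end{proof}

\subsection{The long-wave limit}

Define the symbols
\[
\Lambda_\eps(k)\coloneqq\big(1+\eps^{-2}M_{c_0}(\eps k)\big)^{1/2},\qquad\Lambda_0(k)\coloneqq\big(1+4(\sigma-\sigma_0)k^2\big)^{1/2},
\]
and use the same letters for the associated multipliers. By \eqref{symbol},
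\begin{equation}\label{Lambda}
\Lambda_\eps(k)\ge C^{-1}\big(1+\min\{\abs k,\eps^{-1}\}\big),
\end{equation}
and $\Lambda_\eps\to\Lambda_0$ locally uniformly. It follows that $\Lambda_\eps^{-1}\to\Lambda_0^{-1}$ uniformly on $\R$. For $B\in\X$ and $\mu\in[1/2,2]$, we set
\begin{equation}\label{scaling}
c=c_0-\eps^2\mu,\qquad a(\alpha)=\eps^2(\Lambda_\eps^{-1}B)(\eps\alpha),\qquad F_\eps(B,\mu)\coloneqq\eps^{-5}\Pot_c(a).
\end{equation}
For fixed $\eps$, the map $B\mapsto a$ is an isomorphism of $\X$, and $\norm a\le\eps^{3/2}\norm B$. The limiting functional will be $F_0(B,\mu)\coloneqq\mathcal J_\mu(\Lambda_0^{-1}B)$, where
\[
\mathcal J_\mu(A)\coloneqq\int_\R\big(2(\sigma-\sigma_0)A'^2+4g^2I_3\mu A^2+4g^3I_4A^3\big)\,dX .
\]

\begin{lemma}\label{limit lemma}
As $\eps\to0$, we have $F_\eps\to F_0$ in $C^3$ on bounded subsets of $\X\times[1/2,2]$.
\end{lemma}

\begin{proof}
We treat the three terms of \eqref{taylor} separately. The remainder contributes $O(\eps^{-5}\eps^6)$, and so do its derivatives.

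The quadratic term has the symbol
\[
1+\frac{\eps^{-2}\big(M_c(\eps k)-M_{c_0}(\eps k)\big)-1}{\Lambda_\eps(k)^2}.
\]
By Lemma~\ref{quadratic lemma}, the numerator is uniformly bounded and tends locally uniformly to $8g^2I_3\mu-1$. The same is true after differentiation in $\mu$. In view of \eqref{Lambda}, the symbol and its $\mu$-derivatives converge uniformly in $k$ to those of $F_0$.

The cubic term is $T^\eps(A,A,A)$, where $A=\Lambda_\eps^{-1}B$ and $T^\eps$ has the symbol $t_c(\eps k_1,\eps k_2)$. From Lemma~\ref{cubic lemma}, and from the boundedness of $T_c$ on $\X$, we get the two estimates
\begin{align*}
\abs{T^\eps(A_1,A_2,A_3)}&\le C\norm{\hat A_1}_{L^1}\norm{A_2}\norm{A_3},\\
\abs{T^\eps(A_1,A_2,A_3)}&\le C\eps^{-1/2}\norm{A_1}\norm{A_2}\norm{A_3}.
\end{align*}
Fix $1<K<1/\eps$, and let $A_j=\Lambda_\eps^{-1}B_j$ with $\norm{B_j}\le1$. Split each $A_j$ into a low, a middle, and a high part, at the frequencies $\abs k=K$ and $\abs k=1/\eps$. By \eqref{Lambda}, the low and middle parts have Fourier transforms bounded in $L^1$. The middle and high parts are $O(1/K)$ in $\X$, and the high part is in fact $O(\eps)$.

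The term with three high factors is $O(\eps^{5/2})$, by the second estimate. Any other term whose factors are not all low contains one factor that is low or middle, and a different factor that is middle or high. It is $O(1/K)$ by the first estimate. The cubic part of $F_0$ likewise differs by $O(1/K)$ from its restriction to low frequencies. On the term with three low factors, the symbols converge uniformly. Letting $\eps\to0$ and then $K\to\infty$, we conclude that the trilinear forms converge in norm. Their $\mu$-derivatives obey the same bounds with an extra factor $\eps^2$, and so tend to zero.
\end{proof}

The construction takes place in $L^2$, but translation invariance supplies the missing regularity.

\begin{lemma}\label{regularity lemma}
If $a$ is a critical point of $\Pot_c$, with $\norm a$ and $\abs{c-c_0}$ sufficiently small, then $a\in H^\infty(\R)$ and $\norm a_{H^1}\le C\norm a$.
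\end{lemma}

\begin{proof}
Write $a=a^{\mathrm{lo}}+a^{\mathrm{hi}}$, splitting at $\abs k=1$. By \eqref{symbol}, $M_{c_0}$ is bounded below for $\abs k\ge1$. The implicit function theorem shows that the high-frequency part of the equation $D\Pot_c(a)=0$ is equivalent, near $0$, to $a^{\mathrm{hi}}=\Phi_c(a^{\mathrm{lo}})$ for a smooth map $\Phi$. Every translate of $a$ is a critical point too, so
\[
a(\cdot+s)=a^{\mathrm{lo}}(\cdot+s)+\Phi_c\big(a^{\mathrm{lo}}(\cdot+s)\big).
\]
The right-hand side is a smooth function of $s$ with values in $\X$, and its first derivative is bounded by $C\norm a$. This proves both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small theorem}]
The functional $\mathcal J_\mu$ has the critical point
\[
A_\mu(X)=-\frac{I_3\mu}{gI_4}\sech^2\bigg(g\sqrt{\frac{I_3\mu}{2(\sigma-\sigma_0)}}\,X\bigg).
\]
The critical value is one third of the quadratic part of $\mathcal J_\mu(A_\mu)$. By scaling, it equals $d_0\mu^{5/2}$ for some $d_0>0$. The Hessian is the Sturm--Liouville operator
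\[
-4(\sigma-\sigma_0)\partial_X^2+8g^2I_3\mu+24g^3I_4A_\mu .
\]
Its essential spectrum is positive, and its kernel is spanned by $A_\mu'$, which has exactly one zero. It therefore has exactly one negative eigenvalue. Consequently $D_B^2F_0(\Lambda_0A_\mu,\mu)$ has a simple negative eigenvalue and a one-dimensional kernel consisting of odd functions, and the rest of its spectrum is positive and bounded away from $0$.

By Lemma~\ref{limit lemma} and the implicit function theorem in the space of even functions, for small $\eps$ and $\mu$ near $1$ there are even critical points $B_{\eps,\mu}$ of $F_\eps(\cdot,\mu)$. They converge to $\Lambda_0A_\mu$ as $\eps\to0$, along with their $\mu$-derivatives. Let $a_c$ be the corresponding critical points of $\Pot_c$ given by \eqref{scaling}. Take $c_*=c_0-\eps^2$, $a_*=a_{c_*}$, and $\chi_*=\chi_{c_*}(a_*)$.

Since $\norm{a_*}=O(\eps^{3/2})$, Lemma~\ref{regularity lemma} shows that $a_*\in H^\infty(\R)$ and that $\norm f_{L^\infty(\Sigma)}\le C\norm{a_*}_{H^1}$ is small. Thus $\re z'>0$ on the convex set $\overline\Sigma$. It follows that $z$ is injective and that the surface is a graph. This verifies Assumption~\ref{bound state assumption}.

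The Hessians $D_B^2F_\eps(B_{\eps,1},1)$ converge in norm to $D_B^2F_0(\Lambda_0A_1,1)$. For small $\eps$, they therefore have a negative direction, and are coercive on a closed subspace of codimension two. Both properties pass to $\Hess$ through the isomorphism $B\mapsto a$. By translation invariance, $\Hess a_*'=0$. Assumption~\ref{spectrum assumption} now follows from the min-max principle.

Next, $\eps^{-5}d(c_0-\eps^2\mu)=F_\eps(B_{\eps,\mu},\mu)$ converges to $d_0\mu^{5/2}$ in $C^2$ near $\mu=1$. Hence
\[
d''(c_*)=\eps\big(\tfrac{15}4d_0+o(1)\big)>0,
\]
and Theorem~\ref{general theorem} applies. Finally, $\Lambda_\eps^{-1}B_{\eps,1}\to A_1$ in $L^2$, and $\norm{\eta_2}\le C\norm{a_*}^2=O(\eps^3)$ by Lemma~\ref{spaces lemma}. Together with the formula for $\hat\eta_1$, this gives \eqref{asymptotics}.
\end{proof}

Theorem~\ref{main} is the combination of Theorem~\ref{small theorem} and Lemma~\ref{wave lemma}.

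\section{Stability of shear flows}\label{shear section}

\begin{proof}[Proof of Theorem~\ref{shear theorem}]
By concavity, $\max U=U(1)$. Let $c_*=U(1)+\delta$ with $0<\delta<1$, choose $c_-\in(U(1),c_*)$, and put $L\coloneqq\max_{[0,1]}\abs{U'}$. Then $V_{c_*}\le(1+L)\delta$ on $[1-\delta,1]$. The trial function $\theta(\beta)=\delta^{-1}(\beta-1+\delta)_+$ in \eqref{N} gives
\[
N_{c_*}(k)\le(1+L)^2(\delta+\delta^3k^2)\le\tfrac12(g+\sigma k^2)
\]
for all $k$, provided that $\delta$ is small. By Lemma~\ref{quadratic lemma}, $M_{c_*}$ is then bounded below by a positive constant, and so $\Pot_{c_*}(a)$ is comparable to $\norm a^2$ near $a=0$.

The proof of Lemma~\ref{residual lemma} applies with $(a_*,\chi_*)=(0,0)$. Combined with \eqref{two sided}, it shows that $E_{c_*}$ is comparable to $\dist(\Omega,u)^2$ for every state with $\norm a$ sufficiently small. Since $E_{c_*}$ is conserved and $\norm{a(t)}$ is continuous, the result follows as in the proof of Theorem~\ref{general theorem}.
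\end{proof}

\appendix

\section{Function spaces}\label{spaces appendix}

Let $\M$ be the Banach space of functions $w$ on $\Sigma$ for which
\[
\norm w_\M\coloneqq\norm w_{L^1}+\norm{(1-\beta)^2w}_{L^\infty}<\infty .
\]
We denote by $\Green$ the Green's operator for $-\Delta$ on $\Sigma$ with Dirichlet conditions.

\begin{lemma}\label{spaces lemma}
\leavevmode
\begin{enumerate}[label=\rm(\alph*)]
\item The maps sending $a\in\X$ to $f\in L^2(\Sigma)$, to $\abs f^2\in\M$, to $f|_{\beta=1}\in L^1+L^2$, and to $\eta\in L^2\cap L^\infty$ are continuous polynomials.
\item The operator $\Green$ is bounded from $L^2(\Sigma)$ to $\Y$ and from $\M$ to $\Y$. In either case $\int\nabla\Green w\cdot\nabla\varphi=\int w\varphi$ for all $\varphi\in\Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $a\mapsto b$ is bounded from $H^{-1/2}(\R)$ to $L^2(\Sigma)$, and from $H^{1/2}(\R)$ to $H^1(\Sigma)$. By interpolation it is bounded from $\X$ to $H^{1/2}(\Sigma)$, which embeds in $L^2\cap L^4$. This proves the claim for $f$. Since $f$ is holomorphic for $\abs\beta<1$ and real on the axis, the mean value property gives $(1-\beta)\abs f\le C\norm f_{L^2(\Sigma)}$, and hence the claim for $\abs f^2$. The trace of $b$ is bounded in $L^2$, which settles the trace of $f$. Finally, $\norm{\eta_1}_{H^1}\le C\norm a$. The Cauchy--Riemann equations give $\eta_2'=\im b^2|_{\beta=1}$, so that $\norm{\eta_2}_{W^{1,1}}\le C\norm a^2$.

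(b) For $L^2$ this is standard, as $H^2(\Sigma)\subset L^\infty$. Let $w\in\M$, and for $\zeta,\tilde\zeta\in\Sigma$ write $\delta=1-\beta$, $\tilde\delta=1-\tilde\beta$, and $r=\abs{\zeta-\tilde\zeta}$. The Green's function of $\Sigma$ is dominated by that of the half-plane $\{\beta<1\}$, which is
\[
\frac1{4\pi}\log\Big(1+\frac{4\delta\tilde\delta}{r^2}\Big).
\]
If $r\ge\delta/2$, then $4\delta\tilde\delta\le24r^2$, so this region contributes at most $C\norm w_{L^1}$ to $\Green w(\zeta)$. On the disk $r<\delta/2$ we have $\abs w\le4\delta^{-2}\norm w_\M$, and the kernel has integral at most $C\delta^2$. Thus $\norm{\Green w}_{L^\infty}\le C\norm w_\M$. When $w$ has compact support in $\Sigma$,
\[
\norm{\nabla\Green w}_{L^2}^2=\int w\,\Green w\le C\norm w_\M^2 ,
\]
and the weak formulation holds. The general case follows by truncating $w$ and passing to the weak limit.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{potential lemma}]
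We can write $Q_c=\chi^2F_1$ and $G_c'(\psi)-\gamma=\chi F_2$, where $F_1$ and $F_2$ are smooth functions of $(\beta,\chi,c)$. Composition with such a function is a smooth operation on $L^\infty$. Since $J=1+2\re f+\abs f^2$, the smoothness of $\Lag$ follows from Lemma~\ref{spaces lemma}(a). It is strictly concave in $\chi$ because $G_c''>0$ and $J\ge0$. Moreover,
\[
D_\chi\Lag_c(a,\chi)\varphi=-\int_\Sigma\big(\nabla\chi\cdot\nabla\varphi+(JG_c'(\psi)-\gamma)\varphi\big),
\]
so that $D_\chi\Lag_c=0$ is the weak form of \eqref{elliptic}. Equivalently,
\[
\chi+\Green\Big(\chi F_2+2G_c'(\psi)\re f+G_c'(\psi)\abs f^2\Big)=0 .
\]
The first two terms in parentheses are smooth maps into $L^2$, and the third is a smooth map into $\M$. The left-hand side is thus a smooth map into $\Y$.

Its derivative with respect to $\chi$ at $(a_*,\chi_*,c_*)$ is $I+\Green q_*$, where $q_*\coloneqq JG_{c_*}''(\psi)$ is nonnegative, and is bounded because $a_*\in H^1(\R)$. This operator has the bounded inverse $I-(-\Delta+q_*)^{-1}q_*$ on $\Y$. The implicit function theorem yields $\chi_c(a)$, and uniqueness follows from strict concavity.
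\end{proof}

\section{Derivative of the Lagrangian}\label{variation appendix}

We prove the first assertion of Lemma~\ref{wave lemma}, omitting the subscript $c$. Let $h$ be holomorphic in $\Sigma$ and real for $\beta=0$, with $h'\in H^\infty(\Sigma)$ and with real limits $h_\pm$ as $\alpha\to\pm\infty$. Consider the variation
\[
\delta z\coloneqq z'h,\qquad\delta b\coloneqq\frac{\delta z'}{2(1+b)},\qquad\delta a\coloneqq\re\delta b|_{\beta=1},\qquad\nu\coloneqq J\im h|_{\beta=1}.
\]
Every Schwartz function $\delta a$ arises in this way, as one sees by integrating $2(1+b)\delta b$ and dividing by $z'$. So does every $\nu\in C_c^\infty(\R)$: take $\im h$ to be the decaying harmonic function with boundary values $0$ and $\nu/J$. It is therefore enough to show that
\begin{equation}\label{first variation}
D_a\Lag(a,\chi)\,\delta a=\int_\R\Big(\frac{\psi_\beta^2}{2J}-G(m)+g\eta-\sigma\kappa\Big)\nu\,d\alpha .
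\end{equation}

Note that $\nu=x_\alpha\,\delta y-y_\alpha\,\delta x$. Using \eqref{length} and integrating by parts, the variation of the first integral in \eqref{lagrangian} is $\int(g\eta-\sigma\kappa)\nu\,d\alpha$. Since $\abs f^2=J-2\re z'+1$ and $G(\psi)=\frac12V^2+\gamma\chi+Q$, the variation of the integral over $\Sigma$ is
\begin{equation}\label{bulk}
\int_\Sigma\big(G(\psi)\,\delta J-V^2\re\delta z'\big).
\end{equation}
Regard $h$ as a vector field, so that $\delta J=\nabla\cdot(Jh)$. By \eqref{elliptic} and the Cauchy--Riemann equations for $h$,
\[
G(\psi)\,\delta J=\nabla\cdot\Big(G(\psi)Jh-(h\cdot\nabla\psi)\nabla\psi+\tfrac12\abs{\nabla\psi}^2h\Big).
\]
Integrate this over $\{\abs\alpha<N\}$. The flux through the bottom is zero, and the flux density through the top is $(G(m)-\psi_\beta^2/(2J))\nu$. As $N\to\infty$, the flux through the sides tends to $(h_+-h_-)\int_0^1V^2$, and so does the integral of $V^2\re\delta z'$. Hence \eqref{bulk} equals $\int(G(m)-\psi_\beta^2/(2J))\nu\,d\alpha$, and \eqref{first variation} follows.

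\end{document}
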